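# Lagrangian area, Bridgeland mass and the Gibbons–Hawking ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Thomas–Yau–Joyce conjectures predict that the volume of a graded Lagrangian in a Calabi–Yau manifold is at least its Bridgeland mass. We prove this for Lagrangian spheres in the exact ALE and ALF spaces given by the Gibbons–Hawking ansatz, with no assumption of symmetry and no bound on the Lagrangian angle. The infimum of area in each Hamiltonian isotopy class equals the mass, and is $2\pi$ times the length of a taut string in the plane. We also prove the inequality on K3 surfaces with rational Kähler class, for Lagrangians filtered by smooth special Lagrangians of decreasing phase.

**Contents.** 1. Introduction. 2. The Gibbons–Hawking ansatz. 3. Holomorphic curves with few intersections. 4. Floer cohomology. 5. Area and mass. Appendix A. Test curves at infinity. Appendix B. Floer cohomology of tame Lagrangians.

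## 1. Introduction

### Context

Oh [Oh] posed the problem of minimizing volume in a Hamiltonian isotopy class of Lagrangians. In a Calabi–Yau manifold $(X,\omega,\Omega)$, calibration gives the lower bound $|Z(L)|$, where $Z(L)=\int_L\Omega$. This solves the problem for classes containing a special Lagrangian. For other classes a homological bound says little. For instance, Seidel [Se1] found infinitely many Lagrangian spheres which are smoothly isotopic but pairwise not Hamiltonian isotopic.

The conjectures of Thomas [Th1], Thomas–Yau [TY] and Joyce [Jo] predict the correct bound. The function $Z$ should be the central charge of a Bridgeland stability condition [Br] on the derived Fukaya category. A graded Lagrangian $L$ then has Harder–Narasimhan factors $A_1,\dots,A_l$, and its *mass* is $\sum_i|Z(A_i)|$. Lagrangian mean curvature flow with surgeries is conjectured to take $L$ to a union of special Lagrangians representing these factors. As the flow decreases volume, one expects the *mass inequality*
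$$\operatorname{Vol}(L)\ \geq\ \operatorname{mass}(L),\tag{1.1}$$
and one expects it to be sharp. See [HKKP] for a categorical framework built around this picture.

The closest result to (1.1) is due to Y. Li [Li, §3]. He obtains volume bounds of this form for exact, almost calibrated Lagrangians, assuming that certain moduli spaces of holomorphic curves satisfy automatic transversality and a positivity condition. In complex dimension at least two, we know of no earlier unconditional determination of the least volume in a class whose mass exceeds $|Z|$.

### Main results

Let $S\subset\mathbb C\subset\mathbb R^3$ be a set of $k\geq2$ points, and let $\mu:X\to\mathbb R^3$ be an ALE or ALF hyperkähler 4-manifold given by the Gibbons–Hawking ansatz with centres $S$. We take the Kähler form $\omega$ associated with the direction normal to $\mathbb C$. It is exact, and $(X,\omega)$ is the $A_{k-1}$ Milnor fibre.

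An *arc* is a smooth embedded path $\gamma\subset\mathbb C$ which joins two distinct points of $S$ and otherwise avoids $S$. Lotay–Oliveira [LO1] showed that the circle-invariant Lagrangian sphere $L_\gamma=\mu^{-1}(\gamma)$ has area $2\pi\operatorname{Length}(\gamma)$, and is special Lagrangian exactly when $\gamma$ is straight. This dictionary is our starting point. Define the *taut length*
$$\ell(\gamma)=\inf\{\operatorname{Length}(\tilde\gamma):\ \tilde\gamma\text{ is isotopic to }\gamma\text{ through arcs}\}.$$

**Least area.** Our first main result says that breaking the circle symmetry cannot save any area.

**Theorem 1.1.** *For every arc $\gamma$,*
$$\inf\{\operatorname{Area}(L):\ L\subset X\text{ is Hamiltonian isotopic to }L_\gamma\}=2\pi\,\ell(\gamma).$$
*The infimum is attained if and only if the class contains a special Lagrangian.*

By Wu [Wu], every Lagrangian sphere in the Milnor fibre is Hamiltonian isotopic to some $L_\gamma$. Theorem 1.1 therefore solves Oh's problem for all Lagrangian spheres in $X$. By contrast, the results on Lagrangians in [LO1], and the flow through singularities in [LO2], concern circle-invariant ones.

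**Bridgeland mass.** Let $\mathcal D$ be the triangulated subcategory of the derived Fukaya category generated by the $L_\gamma$. Consider a stability condition on $\mathcal D$ with central charge $Z$, in which each graded special Lagrangian sphere is semistable with phase equal to its Lagrangian angle. These are the stability conditions studied by Thomas [Th2]. We measure phases in radians.

**Corollary 1.2.** *For any such stability condition, the infimum of area in the Hamiltonian isotopy class of $L_\gamma$ equals $\operatorname{mass}(L_\gamma)$. In particular, (1.1) holds and is sharp.*

**Seidel's knotted spheres.** The simplest case measures the cost in area of symplectic knotting.

**Corollary 1.3.** *Suppose that $S$ consists of three collinear points. Let $B_1,B_2$ be the two special Lagrangian spheres and let $\tau$ be the Dehn twist in $B_1$. The infimum of area in the Hamiltonian isotopy class of $\tau^n(B_2)$ is $\operatorname{Area}(B_2)+|n|\operatorname{Area}(B_1)$.*

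For even $n$, all of these spheres are smoothly isotopic to $B_2$.

**K3 surfaces.** Our second main result is the mass inequality in a compact setting.

**Theorem 1.4.** *Let $(X,\omega,\Omega)$ be a K3 surface with a Ricci-flat Kähler form whose class is rational up to scale. Let $L$ be a closed, embedded, graded Lagrangian. Suppose that in the derived Fukaya category there are exact triangles*
$$E_{i-1}\to E_i\to L_i\to E_{i-1}[1]\quad(1\le i\le l),\qquad E_0=0,\quad E_l\cong L,$$
*where the $L_i$ are closed embedded special Lagrangians with angles $\theta_1\geq\dots\geq\theta_l$. Then*
$$\operatorname{Area}(L)\ge\sum_{i=1}^l\operatorname{Area}(L_i).$$

The existence of the filtration is a hypothesis here, and we do not treat singular factors. None of our arguments uses the flow.

### Outline of the proofs of Theorems 1.1 and 1.4

**Directions.** The area of a Lagrangian $L$ is determined by the integrals $\int_L|\omega^\alpha|$, where $\omega^\alpha=\operatorname{Re}(e^{-i\alpha}\Omega)$. We bound these for one $\alpha$ at a time. The form $\omega^\alpha$ is Kähler for a complex structure $I^\alpha$, and $I^\alpha$-holomorphic curves are Lagrangian for $\omega$.

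**Test curves.** Combining Floer theory with a Crofton formula is an idea of Kleiner and Oh [Oh]; see also [IOS, CGG]. A random $I^\alpha$-holomorphic curve meets $L$ too often to give a sharp bound, because nearby intersection points have both signs. The main new step is to cancel these points. We take a union of many random curves, move them so that intersections of opposite sign coincide, and smooth the resulting nodes off $L$. This gives a curve $P$, in a class close to $r[\omega^\alpha]$, which meets $L$ in at most about $r\int_L|\omega^\alpha|$ points.

**Floer cohomology.** Joining the points of $S$ by segments, in the order in which they occur in the direction $e^{i\alpha}$, gives a chain of special Lagrangians. By Khovanov–Seidel [KS], $L_\gamma$ is built from shifts of these spheres. A degree argument shows that different shifts cannot cancel in $HF^*(P,L)$. The resulting lower bound for $\int_L|\omega^\alpha|$ integrates to the taut length.

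### Summary

- Section 2 recalls the dictionary of [LO1] and proves a Crofton formula for taut length.
- Section 3 constructs the test curves. Its main result holds in any complex surface.
- Section 4 bounds their intersections with $L$ from below.
- Section 5 deduces the results stated above.
- Appendices A and B deal with the noncompactness of the test curves in the Gibbons–Hawking case.

## 2. The Gibbons–Hawking ansatz

### 2.1. Definitions

On a hyperkähler 4-manifold $(X,\omega_1,\omega_2,\omega_3)$ we set $\omega=\omega_3$ and $\Omega=\omega_1+i\omega_2$. A *graded Lagrangian* is an oriented $\omega$-Lagrangian $L$ with a function $\theta:L\to\mathbb R$ such that $\Omega|_L=e^{i\theta}\mathrm{vol}_L$. Since $\omega^\alpha|_L=\cos(\theta-\alpha)\,\mathrm{vol}_L$, we have
$$\operatorname{Area}(L)=\frac12\int_0^\pi\Big(\int_L|\omega^\alpha|\Big)\,d\alpha.\tag{2.1}$$
A tangent plane of $L$ is $I^\alpha$-complex exactly when $\theta\equiv\alpha \pmod \pi$. A smooth $I^\alpha$-holomorphic curve is a graded Lagrangian with $\theta=\alpha$.

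Given $S=\{p_1,\dots,p_k\}\subset\mathbb C\times\{0\}$ and $m\ge0$, the Gibbons–Hawking manifold $\mu:X\to\mathbb R^3$ is a circle bundle over $\mathbb R^3\setminus S$, completed by one point over each $p_j$. Its structure is given by
$$\phi=m+\sum_{j=1}^k\frac1{2|\mu-p_j|},\qquad d\eta=-*d\phi,\qquad \omega_1=\eta\wedge d\mu_1+\phi\,d\mu_2\wedge d\mu_3,$$
and cyclic permutations, where $\eta$ is a connection form. It is ALE if $m=0$ and ALF if $m>0$.

**Lemma 2.1** (Lotay–Oliveira [LO1, §§4–5]). *For an arc $\gamma$, the surface $L_\gamma$ is an embedded Lagrangian sphere of area $2\pi\operatorname{Length}(\gamma)$. Its Lagrangian angle is the argument of the tangent vector of $\gamma$. Isotopic arcs give Hamiltonian isotopic spheres.*

### 2.2. Taut length

Call $\alpha$ *generic* if no difference $p_i-p_j$, with $i\ne j$, is parallel or perpendicular to $e^{i\alpha}$. For such $\alpha$, put $u_\alpha(z)=\operatorname{Re}(e^{-i\alpha}z)$, and label the points so that $u_j=u_\alpha(p_j)$ increases with $j$.

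Let $n_j$ be the least number of points in which an arc isotopic to $\gamma$ meets the line $\{u_\alpha=t\}$, for $t\in(u_j,u_{j+1})$. This does not depend on $t$. For $t\notin[u_1,u_k]$ the corresponding number is zero. Define
$$W_\alpha(\gamma)=\sum_{j=1}^{k-1}n_j(u_{j+1}-u_j),\qquad \operatorname{Var}_\alpha(\gamma)=\int_\gamma|du_\alpha|.$$
Since $\operatorname{Var}_\alpha(\tilde\gamma)=\int\#(\tilde\gamma\cap\{u_\alpha=t\})\,dt$, every $\tilde\gamma$ isotopic to $\gamma$ satisfies $\operatorname{Var}_\alpha(\tilde\gamma)\ge W_\alpha(\gamma)$. One can approach equality in one direction at no cost in the others.

**Lemma 2.2.** *Given an arc $\gamma$, a generic $\alpha$ and $\varepsilon>0$, there is an isotopic arc $\tilde\gamma$ with*
$$\operatorname{Var}_\alpha(\tilde\gamma)\le W_\alpha(\gamma)+\varepsilon,\qquad \operatorname{Var}_\beta(\tilde\gamma)\le\operatorname{Var}_\beta(\gamma)+\varepsilon\quad\text{for all }\beta.$$

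*Proof.* After a $C^1$-small perturbation, $u_\alpha|_\gamma$ has a finite number $c$ of critical points, all nondegenerate. Given $\delta>0$, choose finitely many level lines of $u_\alpha$ which avoid $S$ and are transverse to $\gamma$. Choose them so that consecutive lines are at most $\delta$ apart and $\gamma\cup S$ lies between the outermost two.

Suppose that $\gamma$ meets one of these lines more often than its isotopy class requires. By the bigon criterion [FM, §1.2], a subarc of $\gamma$ and a segment of that line bound a disc disjoint from $S$. Take an innermost such disc among all the lines. Push the subarc across it, so that it runs alongside the segment, just beyond the line, with a single critical point of $u_\alpha$.

This move lowers the total number of crossings and does not increase the number of critical points. A segment minimizes every $\operatorname{Var}_\beta$ among paths with its endpoints, so the move increases $\operatorname{Var}_\beta$ by as little as we wish, uniformly in $\beta$.

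After finitely many moves we reach an arc $\tilde\gamma$ which meets all the chosen lines minimally. The function $t\mapsto\#(\tilde\gamma\cap\{u_\alpha=t\})$ is at most $c+1$. It is constant, hence minimal, on each gap between consecutive lines which contains no critical value and no $u_j$. Therefore
$$\operatorname{Var}_\alpha(\tilde\gamma)\le W_\alpha(\gamma)+(c+1)(c+k)\delta,$$
and we take $\delta$ small. $\square$

We deduce a version for arcs of a formula for flat surfaces due to Duchin–Leininger–Rafi [DLR].

**Proposition 2.3** (Crofton formula for taut length). *We have $\ell(\gamma)=\frac12\int_0^\pi W_\alpha(\gamma)\,d\alpha$.*

*Proof.* There are $\delta_M\to0$ such that $\frac\pi{2M}\sum_{i=1}^M|\cos(\theta-i\pi/M)|$ is within $\delta_M$ of $1$ for all $\theta$. Put $\alpha_i=\alpha+i\pi/M$, and suppose that these directions are all generic. For every arc, $\frac\pi{2M}\sum_i\operatorname{Var}_{\alpha_i}$ then lies between $1-\delta_M$ and $1+\delta_M$ times its length.

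Applying Lemma 2.2 to $\alpha_1,\dots,\alpha_M$ in turn shows that the infimum of $\sum_i\operatorname{Var}_{\alpha_i}$ over the isotopy class is $\sum_iW_{\alpha_i}(\gamma)$. Hence
$$(1-\delta_M)\,\ell(\gamma)\le\frac\pi{2M}\sum_{i=1}^MW_{\alpha_i}(\gamma)\le(1+\delta_M)\,\ell(\gamma).$$
The function $\alpha\mapsto W_\alpha(\gamma)$ is $\pi$-periodic, and it is measurable as an infimum of continuous functions. Average over $\alpha$ and let $M\to\infty$. $\square$

**Example 2.4** (Collinear points). If $S\subset\mathbb R$, the crossing number associated with each gap between consecutive points is independent of $\alpha$. Thus $\ell(\gamma)=\sum_jn_j|p_{j+1}-p_j|$.

### 2.3. Complex structures

Fix a generic $\alpha$, and rotate the plane so that $\alpha=0$. By Hitchin [Hi] and LeBrun [Le], for every $m\ge 0$ the complex surface $(X,I^\alpha)$ is
$$\Big\{xy=\prod_{j=1}^k(w-w_j)\Big\}\subset\mathbb C^3.\tag{2.2}$$
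Here $w=\mu_2+i\mu_3$, the numbers $w_j=\operatorname{Im}p_j$ are distinct, and the circle acts on $x,y$ with weights $1,-1$. The curves $D_j=\{x=0,\ w=w_j\}$ have complement $\mathbb C^*\times\mathbb C$, so their classes generate $H^2(X,\mathbb Z)$. Their sum is the divisor of $x$.

Since $w$ is the moment map for $\omega_2+i\omega_3$, this form equals $-i\,dx\wedge dw/x$ for every $m$. Thus (2.2) identifies $(X,\omega,I^\alpha)$ with its ALE counterpart. We write $g_0$ for the ALE metric and $J_0$ for its complex structure with Kähler form $\omega$. On the ALE space, a multiple of $\sum_j|\mu-p_j|$ is an exhausting Kähler potential for $\omega$.

**Definition 2.5** (Tame surfaces). A properly embedded surface $P\subset X$ is *tame* if, for the metric $g_0$, it has bounded second fundamental form and an embedded tubular neighbourhood of constant radius.

## 3. Holomorphic curves with few intersections

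Let $Y$ be a connected complex surface. Let $\Sigma\subset Y$ be a closed, oriented, embedded real surface whose complex points form a set of measure zero. Let $\mathcal L\to Y$ be a holomorphic line bundle, and let $V\subset H^0(Y,\mathcal L)$ be a finite-dimensional Hermitian space whose Kodaira map is an embedding near $\Sigma$. Denote by $\varpi$ the pullback of the Fubini–Study form, normalized so that lines have area one.

**Theorem 3.1.** *For every $\varepsilon>0$ there are $N\geq1$ and $s\in H^0(Y,\mathcal L^N)$ such that $s|_\Sigma$ is transverse to the zero section and has at most $N\big(\int_\Sigma|\varpi|+\varepsilon\big)$ zeros.*

For Lagrangian $\Sigma$, curves avoiding $\Sigma$ appear in work of Duval–Sibony [DS] and Auroux–Gayet–Mohsen [AGM]. Theorem 3.1 is a quantitative counterpart for general surfaces, and its proof is different.

Throughout the proof, a *zero* of a section means a zero on $\Sigma$. We write $V_d\subset H^0(Y,\mathcal L^d)$ for the span of products of $d$ elements of $V$. If $s$ has nondegenerate zeros, we put
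$$\nu_s=\sum_{s(y)=0}\operatorname{sign}(y)\,\delta_y.$$
We use $\|\cdot\|$ for the total variation of a signed measure, so $\|\nu_s\|$ is the number of zeros.

### 3.1. Random sections

We start from the classical Crofton formula.

**Lemma 3.2.** *Let $s$ be uniformly distributed on the unit sphere of $V$. Almost surely its zeros are nondegenerate and avoid any given null subset of $\Sigma$. Moreover, $\mathbb E\|\nu_s\|<\infty$ and $\mathbb E\,\nu_s=\varpi|_\Sigma$.*

*Proof.* The manifold $\{(y,[s])\in\Sigma\times\mathbb P(V):s(y)=0\}$ is compact, fibres over $\Sigma$, and has the same dimension as $\mathbb P(V)$. Apply Sard's theorem and the area formula to its projection to $\mathbb P(V)$. This gives all the claims but the last. It also expresses $\mathbb E\,\nu_s$ as the pullback of a 2-form on $\mathbb P(V^*)$ obtained by fibre integration. That form is unitarily invariant and has integral one over a line, so it is the Fubini–Study form. $\square$

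### 3.2. Moving zeros

Call $s\in V_d$ *movable* if its zeros $y_1,\dots,y_l$ are nondegenerate and the evaluation map $V_d\to\bigoplus_a\mathcal L^d_{y_a}$ is onto. This is an open condition. By taking products, we can obtain a Crofton formula which involves only movable sections.

**Lemma 3.3.** *Given $\varepsilon>0$, there are $d\geq1$ and a random section $s\in V_d$, taking values in a compact set of movable sections, such that*
$$\|\mathbb E\,\nu_s-d\cdot\varpi|_\Sigma\|\le2\varepsilon d.$$
*The probability that $s$ vanishes at any given point of $\Sigma$ is zero.*

*Proof.* Condition the random section of Lemma 3.2 on having at most $n$ zeros, where $n$ is so large that its mean signed zero measure changes by at most $\varepsilon$. Set
$$M=2n-2,\qquad d=n(M+1)=\tfrac12(M+1)(M+2).$$
Since $V$ contains three algebraically independent sections, $\dim V_M\geq d$.

Take independent copies $s_1,\dots,s_d$ of the conditioned section. List the zeros of $s_i$ measurably as $y_{i,1},\dots,y_{i,n}$, completing the list with independent uniformly distributed points of $\Sigma$ if necessary. Each $y_{i,a}$ has an absolutely continuous law, and almost surely all these points are distinct.

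A nonzero holomorphic section vanishes only on a null subset of $\Sigma$. Indeed, any density point of this subset at which the zero curve is smooth is a complex point of $\Sigma$. It follows by induction that any $d$ independent points with absolutely continuous laws almost surely impose independent conditions on $V_M$.

Fix $(i,a)$. For each $b\in\{1,\dots,n\}$, apply this observation to $y_{i,a}$ together with the points $y_{j,b}$ for $j\ne i$. We obtain $t_b\in V_M$ which vanishes at all these $y_{j,b}$ but not at $y_{i,a}$. Choose also $t_b'\in V$ which does not vanish at $y_{i,a}$, but does vanish at $y_{i,b}$ if $b\ne a$. Then $\prod_bt_bt_b'\in V_d$ vanishes at every listed point except $y_{i,a}$.

Thus $s=s_1\cdots s_d$ is almost surely movable. Since $\nu_s=\sum_i\nu_{s_i}$, its mean is within $\varepsilon d$ of $d\cdot\varpi|_\Sigma$. Finally, $\|\nu_s\|\le nd$, so conditioning on a sufficiently large compact set of movable sections changes the mean by at most $\varepsilon d$. $\square$

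**Lemma 3.4.** *Let $\mathcal K\subset V_d$ be a compact set of movable sections. There is $\delta>0$ with the following properties. The zeros $y_a$ of any $s\in\mathcal K$ are more than $\delta$ apart. Given points $y_a'\in\Sigma$ within $\delta$ of $y_a$, there is a movable $s'\in V_d$ whose zeros are exactly the $y'_a$, with the same signs as the $y_a$.*

*Proof.* By compactness it suffices to treat $s$ near a fixed $s_0\in\mathcal K$. For small $\delta$, evaluation at the $y_a'$ has a uniformly bounded right inverse, and $s(y_a')=O(\delta)$. We may therefore correct $s$ by $O(\delta)$ to obtain $s'$ vanishing at all the $y_a'$. Being close to $s_0$, the section $s'$ is movable. It has exactly one zero near each zero of $s_0$, with the same sign, and no others. $\square$

### 3.3. Cancelling zeros (Proof of Theorem 3.1)

Take $d$ and the random section $s$ from Lemma 3.3, and take $\delta$ from Lemma 3.4. Partition $\Sigma$ into finitely many Borel sets $A$ of diameter less than $\delta$. By the law of large numbers, for large $q$ we can choose samples $s_1,\dots,s_q$ of $s$, no two with a common zero, such that
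$$\sum_A\Big|\sum_{i=1}^q\nu_{s_i}(A)\Big|\le qd\Big(\int_\Sigma|\varpi|+3\varepsilon\Big).\tag{3.1}$$

Within each $A$, pair positive zeros with negative zeros until one kind is exhausted. Partners belong to different sections, since each $s_i$ has at most one zero in $A$. Using Lemma 3.4, modify the $s_i$ so that each paired negative zero moves to its partner and all other zeros stay fixed.

The product $f=s_1\cdots s_q$ now has two kinds of zeros. The unpaired zeros are nondegenerate, and their number is the left-hand side of (3.1). At each remaining zero, which we call a *node*, exactly two factors vanish, with opposite signs.

Consider a node $y$, which is a positive zero of $s_i$ and a negative zero of $s_j$. Trivialize $\mathcal L$ near $y$ and use $\zeta=s_i$ as an oriented complex-valued coordinate on $\Sigma$. Then
$$f/s_i=a\bar\zeta+b\zeta+O(|\zeta|^2),\qquad |a|>|b|.$$
Hence, on a neighbourhood of $y$ in $\Sigma$,
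$$\operatorname{Re}(f/a)\ge\big(1-|b/a|\big)|\zeta|^2-C|\zeta|^3\ge0.\tag{3.2}$$

As $s_i$ is movable, there is $t\in V_d$ which vanishes at all zeros of $s_i$ except $y$. The section $t^2\prod_{l\ne i,j}s_l\in V_{qd}$ is nonzero at $y$ and vanishes at every other node. A linear combination of these sections gives $g\in V_{qd}$ which, at each node, takes the value $a$ associated with that node in the chosen trivialization.

By (3.2), there is a fixed neighbourhood of each node on which $\operatorname{Re}((f+\tau g)/a)>0$ for all $\tau>0$. So $f+\tau g$ has no zeros there. Outside these neighbourhoods, for small $\tau$, it has one nondegenerate zero near each unpaired zero of $f$, and no others. By (3.1), this proves Theorem 3.1 with $N=qd$ and $3\varepsilon$ in place of $\varepsilon$. $\square$

### 3.4. Test curves

To replace $\varpi$ by a given Kähler form, we use Tian's theorem [Ti] in the form of [MM, Theorem 6.1.1]. Let $(Y,\Theta)$ be a complete Ricci-flat Kähler surface, and let $\mathcal L$ be a Hermitian holomorphic line bundle whose Chern form $\kappa$ is bounded below by a positive multiple of $\Theta$. If $(S_i)$ is an orthonormal basis of the $L^2$ holomorphic sections of $\mathcal L^p$, then $p^{-2}\sum_i|S_i|^2$ converges locally smoothly to a positive function as $p\to\infty$.

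Suppose that $Y$ is projective or affine. Truncate the basis and, if necessary, add finitely many small sections to obtain an embedding near $\Sigma$. This gives $V\subset H^0(Y,\mathcal L^p)$ as in Theorem 3.1, with $\varpi/p$ as close to $\kappa$ along $\Sigma$ as we wish. Therefore
$$\textit{the conclusion of Theorem 3.1 holds with }\kappa\textit{ in place of }\varpi.\tag{3.3}$$

**Proposition 3.5** (Test curves). *Let $X$ be a Gibbons–Hawking manifold as in §2 and let $\alpha$ be generic. Let $L,B_1,\dots,B_{k-1}\subset X$ be closed, oriented, embedded surfaces, and suppose that the $I^\alpha$-complex points of $L$ form a null set. Given $\varepsilon>0$, there are $r>0$ and a tame smooth $I^\alpha$-holomorphic curve $P$, transverse to all these surfaces, such that*
$$\#(P\cap L)\le r\Big(\int_L|\omega^\alpha|+\varepsilon\Big),\qquad P\cdot B_j\ge r\Big(\int_{B_j}\omega^\alpha-\varepsilon\Big).$$

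*Proof.* Let $\psi$ be a strictly plurisubharmonic exhaustion of the affine surface (2.2), chosen to be negative on the given surfaces. The Chern forms of the bundles $\mathcal O(D_j)$ span $H^2(X,\mathbb R)$. Add a small combination of them to $\omega^\alpha$, so that the sum has rational class and is close to $\omega^\alpha$ on $\{\psi\le1\}$.

Next add $i\partial\bar\partial\chi(\psi)$, where $\chi$ is convex, vanishes on $(-\infty,0]$, and grows sufficiently fast. We obtain a Kähler form $\omega'\ge\frac12\omega^\alpha$ with rational class, which is as close as we wish to $\omega^\alpha$ on the given surfaces.

For some integer $q>0$, the class $q[\omega']$ is the Chern class of $\mathcal L=\mathcal O(\sum_ja_jD_j)$. After multiplying $q$ by $k$ and subtracting a multiple of the principal divisor $\sum_jD_j$, we may assume that $\sum_ja_j=0$. By the $\partial\bar\partial$-lemma on a Stein manifold, $q\omega'$ is the Chern form of a metric on $\mathcal L$.

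Now (3.3) gives a section of some $\mathcal L^N$ whose zeros on $L$ are nondegenerate and satisfy the first inequality, with $r=qN$. By Proposition A.1, an arbitrarily small perturbation of this section on compact sets cuts out a tame smooth curve $P$ transverse to all the surfaces. The number of zeros on $L$ is unchanged, and $P\cdot B_j=r\int_{B_j}\omega'$. $\square$

## 4. Floer cohomology

Let $\mathcal F(X)$ be the Fukaya category of closed graded Lagrangians over the Novikov field, with spin structures understood. In the Gibbons–Hawking case its objects are exact, as in [Se2]. In the K3 case we use the construction in [Se3, SS]. Hamiltonian isotopies induce isomorphisms of objects.

Let $P$ be a graded Lagrangian, which is tame in the Gibbons–Hawking case and closed in the K3 case. We need two facts.

- $HF^*(P,-)$ is a cohomological functor on $D^b\mathcal F(X)$.
- If $L$ is transverse to $P$, then $HF^*(P,L)$ is the cohomology of a complex with basis $P\cap L$.

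For K3 surfaces these are part of the construction. For tame $P$ they are checked in Appendix B.

### 4.1. Degrees

We follow the conventions of [Jo], so that $L[1]$ has grading $\theta_L+\pi$. At a transverse intersection point $y$ of $P$ and $L$, choose unitary coordinates in which $T_yP=\mathbb R^2$ and $T_yL=e^{i\psi_1}\mathbb R\oplus e^{i\psi_2}\mathbb R$, with $\psi_1,\psi_2\in(0,\pi)$. Then
$$\deg y=\frac{\psi_1+\psi_2+\theta_P(y)-\theta_L(y)}\pi,\tag{4.1}$$
and the sign of the intersection is $(-1)^{\deg y+1}$. We read off the following.

**Lemma 4.1.** *Suppose that $P$ and a closed graded Lagrangian $K$ are transverse, and that $|\theta_P-\theta_K|<\pi$ on $P\cap K$. Then $HF^*(P,K)$ is supported in degrees $0,1,2$ and has Euler characteristic $-P\cdot K$.*

### 4.2. A lower bound for intersections

The next result explains why the order of the factors matters.

**Proposition 4.2** (No cancellation between shifts). *Suppose that there are exact triangles*
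$$E_{i-1}\to E_i\to K_i[h_i]\to E_{i-1}[1],\qquad E_0=0,\quad E_l\cong L,\quad h_1\ge\dots\ge h_l.$$
*If each pair $(P,K_i)$ is as in Lemma 4.1, and $P$ is transverse to $L$, then*
$$\#(P\cap L)\ge\sum_{i=1}^lP\cdot K_i.$$

*Proof.* Write $H^*=HF^*(P,-)$. For $h\in\mathbb Z$, let $F_h=E_i$, where $i$ is the number of indices $j$ with $h_j\geq h$. Form the exact triangles
$$F_{h+1}\to F_h\to G_h\to F_{h+1}[1],\qquad F_h\to L\to Q_h\to F_h[1].$$
The objects $F_{h+1}$, $G_h$ and $Q_h$ are iterated extensions of the $K_i[h_i]$ with $h_i>h$, $h_i=h$ and $h_i<h$, respectively.

By Lemma 4.1, $H^*(K_i[h_i])$ is supported in degrees $-h_i$, $1-h_i$ and $2-h_i$. Hence
$$H^{2-h}(F_{h+1})=0,\qquad H^{-h}(Q_h)=0.$$
It follows that $H^{1-h}(F_h)$ surjects onto $H^{1-h}(G_h)$ and injects into $H^{1-h}(L)$.

Moreover, $H^*(G_h)$ is supported in degrees $-h$, $1-h$ and $2-h$, so its Euler characteristic bounds the middle group from below. Thus
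$$\dim H^{1-h}(L)\ge\dim H^{1-h}(G_h)\ge\sum_{h_i=h}P\cdot K_i.$$
Sum over $h$, and use $\#(P\cap L)\ge\dim H^*(L)$. $\square$

### 4.3. Khovanov–Seidel complexes

We return to the Gibbons–Hawking case. Fix a generic $\alpha$ and label the points as in §2.2. By Lemma 2.1, the spheres
$$B_j=\mu^{-1}([p_j,p_{j+1}]),\qquad j=1,\dots,k-1,$$
form a chain of special Lagrangians. We grade them with angles in $(\alpha-\frac\pi2,\alpha+\frac\pi2)$, so that
$$\int_{B_j}\omega^\alpha=2\pi(u_{j+1}-u_j).\tag{4.2}$$

Consecutive spheres meet transversely at one point. The classes $B_j$ and $B_j+B_{j+1}$ are represented by Lagrangian spheres, so they have square $-2$, and hence $B_j\cdot B_{j+1}=1$. By Lemma 4.1, $HF^*(B_j,B_{j\pm1})$ lies in degree one. We use the following known description of $L_\gamma$.

**Theorem 4.3** (Khovanov–Seidel, Seidel–Thomas, Seidel). *With any grading, $L_\gamma$ is isomorphic in $D^b\mathcal F(X)$ to a twisted complex consisting of $n_j$ shifted copies of $B_j$ for each $j$. Every component of its differential lies in some $HF^1(B_j,B_{j\pm1})$ or $HF^2(B_j,B_j)$.*

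This statement is assembled from the literature as follows. The sphere $L_\gamma$ is a matching cycle for the Lefschetz fibration $\mu_1+i\mu_2$, so it is obtained from $B_1$ by Dehn twists in the $B_j$ and their inverses. These act by algebraic twist functors [Se2, §§16–17], and the Floer algebra of the chain is formal [ST, §4]. The result of applying the twist functors is computed in [KS, §4]. It has one summand for each crossing of $\gamma$, in minimal position, with the lines separating consecutive points, and its differential is given by paths of positive length in the quiver. See also [Th2, §3].

**Corollary 4.4.** *The sphere $L_\gamma$ has a filtration with factors $K_i[h_i]$, where $h_1\geq h_2\geq\cdots$, as in Proposition 4.2. Each $K_i$ is one of the $B_j$, and $B_j$ occurs exactly $n_j$ times.*

*Proof.* A component of the differential from $B_i[h]$ to $B_j[h']$ lies in $HF^{1+h'-h}(B_i,B_j)$. By Theorem 4.3, it vanishes unless $h'\geq h$. Order the summands by decreasing shift, keeping the order of the twisted complex among summands of equal shift. Every initial segment is then a subcomplex. $\square$

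## 5. Area and mass

### 5.1. Gibbons–Hawking spaces (Proof of Theorem 1.1)

Lemma 2.1 shows that the infimum is at most $2\pi\ell(\gamma)$. We prove the reverse inequality one direction at a time.

**Proposition 5.1.** *If $L$ is Hamiltonian isotopic to $L_\gamma$, then $\int_L|\omega^\alpha|\ge2\pi W_\alpha(\gamma)$ for all but countably many $\alpha$.*

*Proof.* For all but countably many $\alpha$, the direction $\alpha$ is generic and $\{\theta\equiv\alpha\bmod\pi\}$ is a null subset of $L$. Fix such an $\alpha$. Given $\varepsilon>0$, take $r$ and $P$ from Proposition 3.5, applied to $L$ and the chain $B_j$ of §4.3.

The curve $P$ is a tame Lagrangian with constant angle $\alpha$, so each pair $(P,B_j)$ is as in Lemma 4.1. Since $L\cong L_\gamma$ in $\mathcal F(X)$, Proposition 4.2, Corollary 4.4 and (4.2) give
$$r\Big(\int_L|\omega^\alpha|+\varepsilon\Big)\ge\#(P\cap L)\ge\sum_jn_j\,P\cdot B_j\ge r\Big(2\pi W_\alpha(\gamma)-\varepsilon\sum_jn_j\Big).$$
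Divide by $r$ and let $\varepsilon\to0$. $\square$

Integrating over $\alpha$, and using (2.1) and Proposition 2.3, we obtain
$$\operatorname{Area}(L)\ge\pi\int_0^\pi W_\alpha(\gamma)\,d\alpha=2\pi\,\ell(\gamma).$$

If $L$ attains the infimum, it is stationary under Hamiltonian variations, so $\Delta\theta=0$. As $L$ is closed, $\theta$ is constant and $L$ is special Lagrangian. Conversely, a special Lagrangian minimizes area in its homology class. This completes the proof of Theorem 1.1. $\square$

*Proof of Corollary 1.2.* Fix a generic $\alpha$. The spheres $B_j$ belong to the heart $\mathcal A$ consisting of objects with phases in $(\alpha-\frac\pi2,\alpha+\frac\pi2]$. Group the filtration of Corollary 4.4 by shift, as in the proof of Proposition 4.2. Then $G_h[-h]\in\mathcal A$ for every $h$, so the Harder–Narasimhan factors $A_i$ of $L_\gamma$ are those of the objects $G_h$ taken together.

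Since $\operatorname{Re}(e^{-i\alpha}Z)$ is additive and nonnegative on $\mathcal A$, equation (4.2) gives
$$\sum_i\big|\operatorname{Re}\big(e^{-i\alpha}Z(A_i)\big)\big|=\sum_h\operatorname{Re}\big(e^{-i\alpha}Z(G_h[-h])\big)=2\pi W_\alpha(\gamma).$$
Applying $\frac12\int_0^\pi d\alpha$ yields $\operatorname{mass}(L_\gamma)=2\pi\ell(\gamma)$, and Theorem 1.1 finishes the proof. $\square$

*Proof of Corollary 1.3.* The sphere $\tau^n(B_2)$ is Hamiltonian isotopic to $L_\gamma$, where $\gamma$ is obtained from $[p_2,p_3]$ by $n$ half-twists about $[p_1,p_2]$. This arc has $n_1=|n|$ and $n_2=1$. Apply Example 2.4 and Theorem 1.1. $\square$

### 5.2. K3 surfaces (Proof of Theorem 1.4)

Fix $\alpha$ such that $\cos(\theta_i-\alpha)\ne0$ for all $i$. Write $L_i=K_i[h_i]$, where the angle of $K_i$ lies in $(\alpha-\frac\pi2,\alpha+\frac\pi2)$. Then $h_1\ge\dots\ge h_l$. We claim that
$$\int_L|\omega^\alpha|\ \ge\ \sum_i\int_{K_i}\omega^\alpha=\sum_i|\cos(\theta_i-\alpha)|\operatorname{Area}(L_i).\tag{5.1}$$
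Integrating (5.1) over $\alpha\in[0,\pi]$ and using (2.1) proves the theorem.

To prove (5.1), rotate $\Omega$ so that $\alpha=0$. The surface $(X,I^0)$ need not contain any curves, so we first perturb it. By hypothesis, rational classes are dense in $[\omega]^\perp$. We can therefore approximate $([\omega_1],[\omega_2])$ by orthogonal pairs $(c_1,c_2)$ in $[\omega]^\perp$, with $c_1^2=c_2^2=[\omega]^2$ and $c_1$ rational up to scale.

By the local Torelli theorem and the smooth dependence of Yau's Ricci-flat metrics, $(c_1,c_2,[\omega])$ is represented by a hyperkähler triple $(\omega_1',\omega_2',\omega_3')$ which is $C^\infty$-close to the original one. By Moser's argument we may assume that $\omega_3'=\omega$. The Lagrangian angles $\theta'$ for the new structure are close to the old ones, and the Floer degrees are unchanged. In particular, $|\theta'|<\pi$ on each $K_i$.

The complex structure $I'$ with Kähler form $\omega_1'$ is projective, and $q\omega_1'$ is the Chern form of an ample line bundle for some real $q>0$.

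The $I'$-complex points of $L$ are the zeros of $\sin\theta'$. Under a Hamiltonian variation generated by $f$, the angle varies by $\Delta f$, which can be prescribed at any point. By parametric transversality, after an arbitrarily small Hamiltonian perturbation of $L$ these zeros form a curve, and hence a null set.

Given $\varepsilon>0$, apply (3.3) and then perturb the resulting section generically. We obtain $r>0$ and a smooth $I'$-holomorphic curve $P$, dual to $r[\omega_1']$ and transverse to $L$ and all the $K_i$, with
$$\#(P\cap L)\le r\Big(\int_L|\omega_1'|+\varepsilon\Big).$$
The curve $P$ is a closed $\omega$-Lagrangian with $\theta'=0$. Proposition 4.2 therefore gives
$$\#(P\cap L)\ge r\sum_i\int_{K_i}\omega_1'.$$
Divide by $r$, and let $\varepsilon$ and both perturbations tend to zero. This proves (5.1). $\square$

## Appendix A. Test curves at infinity

In this appendix $X$ is the affine surface (2.2), and $\mathcal L=\mathcal O(\sum_ja_jD_j)$ with $\sum_ja_j=0$.

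**Proposition A.1.** *Every holomorphic section of $\mathcal L$ is a locally uniform limit of sections which cut out tame smooth curves, transverse to any given finite collection of closed surfaces.*

*Proof.* Finitely many algebraic sections generate $\mathcal L$. By Cartan's Theorem B, a holomorphic section is a combination of them whose coefficients are restrictions of entire functions on $\mathbb C^3$. It therefore suffices to approximate an algebraic section $s$. Choose a finite-dimensional space $T$ of algebraic sections which contains $s$ and generates $\mathcal L$.

View sections as rational functions. Each $t\in T$ lies in $\mathbb C[x^{\pm1},w]$, and $t\prod_j(w-w_j)^{a_j}$ lies in $\mathbb C[y^{\pm1},w]$. Give $x,y,w$ the weights $k,k,2$. Choose $n\ge\max_j|a_j|$ so that $kn$ exceeds the weight of every monomial occurring in these expressions. Then
$$e_+=x^n,\qquad e_-=y^n\prod_j(w-w_j)^{-a_j}$$
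are sections of $\mathcal L$, which trivialize it on $\{x\ne0\}$ and $\{y\neq0\}$, respectively. Consider
$$s'=t+\delta(e_++e_-),$$
where $\delta\ne0$ is small and $t\in T$ is close to $s$. By Sard's theorem, for almost every $t$ the section $s'$ is transverse to zero on $X$ and on each of the given surfaces.

As $R\to\infty$, the spaces $(X,R^{-2}g_0)$ converge smoothly to the flat cone $\mathbb C^2/\mathbb Z_k$ away from its vertex. In suitable linear coordinates, $(R^{-k}x,R^{-k}y,R^{-2}w)$ converges to $(z_1^k,z_2^k,z_1z_2)$. Every term of $t/e_+$ has negative weight, while
$$e_-/e_+=x^{-2n}\prod_j(w-w_j)^{n-a_j}.$$
Hence $s'/e_+$ converges locally smoothly on $\{z_1\ne0\}$ to $\delta\big(1+(z_2/z_1)^{kn}\big)$. In the same way, $s'/e_-$ converges on $\{z_2\ne0\}$ to $\delta\big(1+(z_1/z_2)^{kn}\big)$.

These limits vanish transversely. The rescalings of $\{s'=0\}$ therefore converge smoothly on annuli, with multiplicity one, to a union of distinct lines. It follows that $\{s'=0\}$ is tame. $\square$

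## Appendix B. Floer cohomology of tame Lagrangians

Let $X$ be as in §2.3 and let $P\subset X$ be a tame graded Lagrangian, with any spin structure. The Kähler potential exhausts $X$ by Liouville domains. We define $\mathcal F(X)$ as in [Se2], using perturbation data equal to $(0,J_0)$ outside compact sets. Weighting polygons by area does not change this exact category over the Novikov field, since the weights can be absorbed by rescaling generators.

**Proposition B.1.** *The complexes $CF^*(P,L)$ form an $A_\infty$-module over $\mathcal F(X)$. If $L$ is transverse to $P$, then $CF^*(P,L)$ may be taken to have basis $P\cap L$, graded by (4.1).*

*Proof.* The module maps count perturbed holomorphic polygons with one side on $P$ and the others on objects of $\mathcal F(X)$, weighted by area. Transversality, gluing and signs are as in [Se2]. For transverse $L$, we take the Hamiltonian term of the pair $(P,L)$ to be zero. Two further points need checking, because $P$ need not be exact or compact.

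*Bubbling.* We use the argument of [Se3, §8]. By Lazzarini [La], a nonconstant holomorphic disc with boundary on $P$ gives rise to a simple one. Since $P$ is graded, such a disc has Maslov index zero. The moduli space of unparametrized simple discs thus has expected dimension $2+0-3=-1$. We may therefore choose a compatible $J_P$, uniformly close to $J_0$, for which $P$ bounds no nonconstant disc.

We use almost complex structures which are uniformly close to $J_0$ near infinity and equal to $J_P$ along the side mapping to $P$. No discs can then bubble off that side. Exactness excludes spheres, and discs on the other sides.

*Escape to infinity.* Take a compact set containing the other boundary conditions and the supports of the Hamiltonian terms. Outside this set, a polygon is pseudoholomorphic and has boundary only on $P$. The metric $g_0$ has bounded geometry and $P$ is tame, so the interior and boundary monotonicity inequalities of [Si] hold with uniform constants. Polygons of bounded energy therefore stay in a compact set.

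Gromov compactness now gives finite counts below each energy level, and the module relations follow as usual. $\square$

An $A_\infty$-module extends to twisted complexes and takes exact triangles to long exact sequences. This gives the two facts used in §4.
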